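# Planar metrics need Θ(k⁴) vertices: tight bounds for planar emulators and distance-preserving minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krauthgamer, Nguyen and Zondiner showed that the distances between $k$ terminals of a weighted graph can be preserved by a minor with $O(k^4)$ vertices. The best lower bound has been $\Omega(k^2)$ since 2012. We prove that the answer is $\Theta(k^4)$. The lower bound holds for an unweighted planar input, and against every planar graph that realizes the terminal metric, whether or not it is a minor. For terminals on $f$ faces we obtain the tight bound $\Theta(f^2k^2)$, and for distortion $1+\varepsilon$ the lower bound $\Omega(\min\{k^4,k/\varepsilon^{3/2}\})$. The construction also gives pseudoline arrangements with monotone paths of quadratic length, closing the gap left by Matoušek in 1991.

## 1. Introduction

Graphs are finite and undirected, with nonnegative edge lengths. Let $G$ have a set $T$ of $k$ *terminals*. A *planar emulator* of $(G,T)$ is a planar graph $H$ with $T\subseteq V(H)$ and $\operatorname{dist}_H=\operatorname{dist}_G$ on $T$. A *distance-preserving minor* is a minor of $G$ that retains the terminals and, with freely chosen edge lengths, has the same terminal distances. We determine how many vertices these graphs need in the worst case.

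### Previous results

Krauthgamer, Nguyen and Zondiner [9] proved that every graph has a distance-preserving minor with $O(k^4)$ vertices. Hence every $k$-point planar metric has a planar realization of that size. They also proved a lower bound of $\Omega(k^2)$. To our knowledge, neither bound has been improved, for minors of general graphs, for minors of planar graphs, or for planar emulators.

When the terminals lie on one face, the optimal emulator size is $\Theta(k^2)$ (Chang and Ophelders [3]; see also [7]). Chen, Pylyavskyy and Tan [4] describe all minimum one-face realizations of a given metric with a prescribed cyclic order. For terminals on $f$ faces, Li, Tan and Zhang [10] construct planar emulators with $O(f^2k^2)$ vertices, and they ask whether $O(k^2)$ vertices always suffice. Deciding whether a metric has any planar realization is NP-hard [5].

An emulator has *distortion* $1+\varepsilon$ if $\operatorname{dist}_G\le \operatorname{dist}_H\le(1+\varepsilon)\operatorname{dist}_G$ on $T$. Chang, Krauthgamer and Tan [2] construct such planar emulators with $\tilde O(k/\varepsilon^{O(1)})$ vertices. The lower bound recorded there is $\Omega(k/\varepsilon)$, from [9].

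### New results

**Theorem 1.** *For every $k$ there is an unweighted planar graph with $k$ terminals and $O(k^4)$ vertices, all of whose planar emulators have $\Omega(k^4)$ vertices and treewidth $\Omega(k^2)$.*

Minors of planar graphs are planar. So Theorem 1 and [9] show that the worst-case size is $\Theta(k^4)$ in all three settings above. In particular, the answer to the question in [10] is negative. The upper bound of [10] is in fact optimal throughout its range.

**Theorem 2.** *For all $1\le f\le k$ there is a plane graph with $k$ terminals on at most $f$ faces, all of whose planar emulators have $\Omega(f^2k^2)$ vertices.*

**Theorem 3.** *For all $k$ and $0<\varepsilon\le1$ there is a planar graph with $k$ terminals, all of whose planar emulators with distortion $1+\varepsilon$ have $\Omega(\min\{k^4,k/\varepsilon^{3/2}\})$ vertices.*

The last result concerns the number of turns of an $x$-monotone path in an arrangement of $\ell$ pseudolines. This number is trivially $O(\ell^2)$. Matoušek [11] constructed examples with $\Omega(\ell^2/\log\ell)$ turns. For straight lines, the bound $\ell^{2-O(1/\sqrt{\log \ell})}$ is known [1].

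**Theorem 4.** *There are simple arrangements of $\ell$ $x$-monotone pseudolines that contain an $x$-monotone path with $\Omega(\ell^2)$ turns.*

### Method

Following [4], two terminal pairs $(p,q)$ and $(p',q')$ *repel* in a metric $D$ if
$$D(p,q)+D(p',q')<\max\{D(p,p')+D(q,q'),\ D(p,q')+D(q,p')\}.$$
A pair may consist of one terminal taken twice. In any realization of $D$, shortest paths for repelling pairs are vertex-disjoint, since exchanging their tails at a common vertex would contradict the inequality.

A family of mutually repelling pairs has at most $k$ members. Two such families can therefore force only a $k\times k$ grid. We instead construct a *sequence* of $\Omega(k^2)$ pairs in which consecutive pairs repel. Their shortest paths must intersect heavily near their ends. However, further repelling relations force each path to lie above its predecessor in a central region. This order is transitive, so the central parts of all the paths are disjoint. Two crossing systems of this kind force $\Omega(k^4)$ vertices.

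The sequence comes from the recursion in Section 2. Grouping curves into bundles and sharing auxiliary objects between bundles is inspired by the constructions of long monotone paths in [11, 1]. Our recursion halves the number of auxiliary points at each level, so no logarithmic factor is lost.

Theorems 1–3 follow from one statement.

**Theorem 5.** *Let $n\ge2$ be a power of two and $m\ge2$ an integer. Put $W=mn^2$ and $N=W-1$. There is a connected plane graph $G$, with positive integer edge lengths of total $O(W^2)$, and a terminal set $T$ with metric $D$, such that:*

1. *$|T|\le4(m+36)n$, the terminals lie on at most $144n$ faces, and $D\le100W$.*
2. *Let $H$ be any planar graph containing $T$ with $|\operatorname{dist}_H-D|<1/4$ on $T$. Then $H$ contains two families, each of $N$ pairwise vertex-disjoint paths, such that every path of the first family meets every path of the second. All these paths are subpaths of shortest paths between terminals.*

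Sections 2–5 prove Theorem 5.

## 2. Many curves and few points

### 2.1 The recursion

Write $n=2^d$. A *wire* is an integer triple $\omega=(a_0,b_0,t_0)$ with $0\le a_0,b_0<n$ and $0\le t_0<m$. There are $W$ wires. For $r=1,\dots,d$ define
$$I_r=\lfloor a_{r-1}/6\rfloor,\qquad J_r=\lfloor b_{r-1}/6\rfloor,$$
$$a_r=2I_r+J_r,\qquad b_r=I_r+2J_r,\qquad t_r=6\,(a_{r-1}\bmod 6)+(b_{r-1}\bmod 6).$$
By induction, $0\le a_r,b_r<n/2^r$. In particular $a_d=b_d=0$.

The triple $(a_r,b_r,t_r)$ determines $(a_{r-1},b_{r-1})$. Consequently,
$$\text{the digits } t_d,\dots,t_{r+1}\text{ determine }(a_r,b_r).\tag{1}$$
So the lexicographic order of $(t_d,\dots,t_0)$ is a total order on the wires. Write it as $\omega_1\prec\dots\prec\omega_W$. The $m$ wires with a given $(a_0,b_0)$ are consecutive in this order.

Put $m_0=m$ and $m_r=36$ for $r\ge1$, so that $0\le t_r<m_r$. For each *level* $r=0,\dots,d$ there is a *left column* and a *right column*. The *heights* of a wire in these two columns are
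$$A_r=m_ra_r+t_r,\qquad B_r=m_rb_r+t_r.$$
Read from left to right, a wire will have heights $A_0,A_1,\dots,A_d,B_d,\dots,B_1,B_0$.

For two wires $\omega,\nu$, let $\Delta$ denote the value of a quantity at $\nu$ minus its value at $\omega$.

**Lemma 6.**

(a) *If $\Delta a_r\le0$ and $\Delta b_r\le0$, then $\Delta A_s\le0$ and $\Delta B_s\le0$ for all $s>r$.*

(b) *If $\Delta a_r\le0\le\Delta b_r$ and these are not both zero, then $\Delta a_s<0<\Delta b_s$ for all $s<r$.*

*Both statements also hold with the signs of all differences reversed.*

*Proof.* (a) We have $\Delta I_{r+1}\le0$ and $\Delta J_{r+1}\le0$. If one of these is negative, then $\Delta a_{r+1}$ and $\Delta b_{r+1}$ are both negative, and so are the two height differences. If both are zero, then $\Delta a_{r+1}=\Delta b_{r+1}=0$ and $\Delta t_{r+1}=6\Delta a_r+\Delta b_r\le0$. In either case the hypothesis and the conclusion hold at level $r+1$. Continue by induction.

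(b) For $r\ge1$ we have
$$3\Delta I_r=2\Delta a_r-\Delta b_r<0,\qquad 3\Delta J_r=2\Delta b_r-\Delta a_r>0.$$
Hence $\Delta a_{r-1}<0<\Delta b_{r-1}$. Continue by induction.

Exchanging $\omega$ and $\nu$ reverses all signs. ∎

**Lemma 7.** *Let $\omega\prec\nu$. Call a column inverted if the height of $\nu$ there is strictly less than that of $\omega$. The set of inverted columns is empty, or consists of the left columns of levels $0,\dots,r$, or consists of the right columns of levels $0,\dots,r$, for some $r<d$.*

*Proof.* Let $q$ be the largest level at which the digits differ. By (1), no column of level at least $q$ is inverted, and $\Delta A_q=\Delta B_q>0$.

Suppose the left column of level $r$ is inverted. Then $r<q$ and $\Delta a_r\le0$. Since $\Delta A_q>0$, Lemma 6(a) forces $\Delta b_r>0$. By Lemma 6(b), all left columns of smaller level are inverted, and $\Delta B_0>0$.

Symmetrically, if a right column is inverted, then so are all right columns of smaller level. In that case $\Delta B_0<0$, so the two cases exclude each other. ∎

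### 2.2 The drawing

Place the left and right columns of level $r$ on the vertical lines with abscissae $-(d+3-r)$ and $d+3-r$. Draw each wire as the polygonal curve through its heights. Perturb the drawn heights by less than $1/4$ so that:

- wires of equal height in a column appear from bottom to top in the order $\prec$;
- no three wires are concurrent.

By Lemma 7, **two wires meet at most once, and they cross if they meet.** Between abscissae $-3$ and $3$ the wires are disjoint straight segments, ordered from bottom to top by $\prec$. The word "height" continues to mean the unperturbed integer.

We *mark* the following points:

- in each column of level $0$, the points at heights $-\frac12,\frac12,\dots,mn-\frac12$;
- in each column of level $r\ge1$, the points at heights $\frac12,\frac32,\dots,36n/2^r-\frac12$.

Each of the two sides has
$$mn+1+36(n-1)=(m+36)n-35$$
marked points. The lowest and highest marked points of a level-$0$ column are its *corners*. They lie below all wires and above all wires, respectively. Denote the lower left corner by $\bot$ and the upper left corner by $\top$.

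For $1\le j\le N$, let $r$ be the largest level at which the digits of $\omega_j$ and $\omega_{j+1}$ differ. By (1), these two wires have the same $(a_r,b_r)$. Let $x_j$ and $y_j$ be the marked points in the left and right columns of level $r$ at heights
$$A_r(\omega_j)+\tfrac12\qquad\text{and}\qquad B_r(\omega_j)+\tfrac12.$$
We call $(x_j,y_j)$ *lane $j$*, and $r$ its level. Both of its points lie above $\omega_j$ and below $\omega_{j+1}$.

A lane has level $0$ exactly when its two wires have the same $(a_0,b_0)$. Since $m\ge2$,
$$\text{of any two consecutive lanes, at least one has level }0.\tag{2}$$

**Lemma 8.** *Let $\omega$ be a wire. Let $\alpha^-,\alpha^+$ be the marked points of the left column of level $0$ at heights $A_0(\omega)-\frac12$ and $A_0(\omega)+\frac12$.*

(a) *Let $x$ be a marked point above $\omega$, and $y$ a marked point below $\omega$. Every wire that separates $\alpha^-$ from $\alpha^+$ passes below $x$ or above $y$.*

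(b) *Suppose that $\omega\in\{\omega_j,\omega_{j+1}\}$ and that lane $j$ has level $r\ge1$. Every wire that separates $x_j$ from $y_j$ has $x_j,\alpha^-,\alpha^+$ on the same side.*

*Proof.* Let $\nu$ be the separating wire.

(a) Here $\Delta A_0=0$, so $\Delta a_0=\Delta t_0=0$. If $\Delta b_0\le0$, then by Lemma 6(a) the height of $\nu$ is at most that of $\omega$ in every column. So $\nu$ passes below $x$. If $\Delta b_0\ge0$, then in the same way $\nu$ passes above $y$.

(b) The heights of $x_j$ and $y_j$ are $36a_r(\omega)+\tau$ and $36b_r(\omega)+\tau$, where $0<\tau<35$. Suppose $\nu$ passes above $x_j$ and below $y_j$. Then
$$36\,\Delta a_r>\tau-t_r(\nu)>36\,\Delta b_r.$$
The middle term has absolute value less than $36$. So $\Delta a_r\ge0\ge\Delta b_r$, and these are not both zero. Lemma 6(b) gives $\Delta a_0>0$, so $\nu$ passes above both $\alpha^-$ and $\alpha^+$. If $\nu$ passes below $x_j$ and above $y_j$, reverse the inequalities. ∎

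## 3. The graph

Rescale the vertical coordinate so that all wires and marked points have ordinates in $(-1,1)$. Call this drawing the *horizontal system*. Superimpose a copy rotated clockwise by $90^\circ$ about the origin, the *vertical system*. Both lie in the cross-shaped closed disc
$$X=\big([-d-3,d+3]\times[-1,1]\big)\ \cup\ \big([-1,1]\times[-d-3,d+3]\big).$$
Each horizontal wire crosses each vertical wire exactly once.

Add four *gates*, namely the segments $\{\pm2\}\times[-1,1]$ and $[-1,1]\times\{\pm2\}$. They divide $X$ into a centre and four *arms*. Number the left, top, right and bottom arms $0,1,2,3$, modulo $4$. Every marked point lies in an arm.

Call the wires and gates *chords*. Each chord splits $X$ into two sides. Two chords meet at most once, and they cross if they meet. The chords divide $X$ into *cells*.

Let $G_0$ be the dual graph, with a vertex for each cell and an edge across each piece of a chord that borders two cells. Put $K=13W$. Give each wire weight $1$ and each gate weight $2K$. The length of an edge is the weight of the chord it crosses.

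The following fact about arrangements is standard; we include a proof.

**Lemma 9.** *Any two cells are joined by a path in $G_0$ that crosses each chord separating them once, and crosses no other chord. Hence their distance in $G_0$ is the total weight of the chords separating them.*

*Proof.* Take a curve in general position between the two cells with the fewest chord crossings. Suppose it crosses a chord $c$ twice, and let $\gamma$ be its part between two consecutive crossings with $c$. Every chord that meets $c$ between these two points separates them, so it is crossed by $\gamma$. Reroute the curve alongside $c$, on the side not containing $\gamma$. This saves at least two crossings, a contradiction. ∎

We identify a marked point with the cell that contains it. The level-$0$ marked points lie on the boundary of $X$, in distinct cells. Draw $G_0$ in $X$ with the vertices of these cells at those points. Now obtain $G$ by adding the following *frame* outside $X$:

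- For each $i$, a *ring edge* joins the two facing corners of arms $i$ and $i+1$.
- A new vertex $z$ is joined, for each $i$, to one corner $u_i$ of arm $i$ by a two-edge path $z\,z_i\,u_i$.

All twelve frame edges have length $3K$. The graph $G$ is plane. Its terminals are the marked cells of both systems, together with $z,z_0,\dots,z_3$. Let $D$ be their metric.

There are at most $4(m+36)n$ terminals. The level-$0$ terminals and the five frame terminals lie on the four faces incident with $z$. There are at most $144(n-1)$ other terminals, so $144n$ faces suffice. The graph has $O(W^2)$ edges of length $1$ and $O(W)$ edges of length $O(W)$. Its total length is therefore $O(W^2)$.

**Coarse distances.** Contract all edges of length $1$, merge parallel edges, and divide lengths by $K$. The centre becomes a vertex $o$, and arm $i$ becomes a vertex $c_i$. The resulting graph $F$ has
$$\text{edges } oc_i \text{ of length }2,\qquad\text{edges } c_ic_{i+1},\ c_iz_i,\ z_iz \text{ of length }3.$$
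Write $\bar x$ for the image in $F$ of a terminal $x$. By Lemma 9, each arm has diameter at most $W$, and the centre has diameter at most $2W$. Thus
$$K\operatorname{dist}_F(\bar x,\bar y)\le D(x,y)\le K\operatorname{dist}_F(\bar x,\bar y)+6W.\tag{3}$$
Since $F$ has diameter at most $8$, with distance at most $7$ between vertices other than $o$, we get $D\le97W$. This proves part 1 of Theorem 5.

**Exact distances.** For terminals in the same arm or in opposite arms,
$$D(x,y)=\text{the total weight of the chords separating $x$ from $y$}.\tag{4}$$
Indeed, within one arm the distance in $G_0$ is at most $W$, less than the length of a frame edge. Between opposite arms it is at most $4K+2W$, whereas a path using a frame edge has length at least $5K$.

If $uu'$ is a ring edge and $x$ is a terminal in the arm of $u$, then
$$D(u',x)=3K+D(u,x).\tag{5}$$
This is because every path from $u'$ to $x$ that avoids the edge $uu'$ has length at least $4K>3K+W$.

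## 4. Repelling pairs of $D$

The *type* of a terminal pair $(x,y)$ is the set $\{\bar x,\bar y\}$. We use three kinds of types:

- *singletons* $\{c_i\}$;
- *edge types*, consisting of the two ends of an edge of $F$ of length $3$;
- the two *diagonals* $\{c_0,c_2\}$ and $\{c_1,c_3\}$.

**Lemma 10.** *Two pairs with disjoint types of these kinds repel, unless their types are the two diagonals.*

*Proof.* By (3) and $K>12W$, it suffices to prove the repelling inequality in $F$ with a margin of at least $1$. Two distinct vertices of $F$ other than $o$ are at distance $3$ if adjacent, and at least $4$ otherwise. In particular, both sums on the right-hand side are at least $6$.

If one type is a singleton, the left-hand side is at most $4$.

If both are edge types, the left-hand side is $6$. As $F$ contains no $K_4$, one of the four cross distances is at least $4$. So the right-hand side is at least $7$.

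If one is a diagonal and the other an edge type, the left-hand side is $7$. Every edge $c_ic_{i+1}$ meets both diagonals, so the edge type contains some $z_i$. This vertex is at distance at least $6$ from some end of the diagonal. So the right-hand side is at least $9$. ∎

**Lemma 11.**

(a) *Let $uu'$ be a ring edge with $u$ in arm $i$. Let $x$ be a terminal in arm $i$, and $y$ a terminal in arm $i$ or $i+2$. If some wire separates $u$ from both $x$ and $y$, then $(u,u')$ repels $(x,y)$.*

(b) *The endpoint pairs of any two distinct ring edges repel.*

*Proof.* (a) By (4), $D(x,y)<D(u,x)+D(u,y)$. By (5),
$$D(u,u')+D(x,y)<3K+D(u,x)+D(u,y)=D(u',x)+D(u,y).$$

(b) Opposite ring edges are covered by Lemma 10. Otherwise the edges are $uu'$ and $vv'$, where $u,v$ are the two corners of one arm. By (5), $D(u',v)+D(v',u)=6K+2D(u,v)>6K$. ∎

The next lemma will order consecutive lanes. It connects lane $j$ to the lower corner and lane $j+1$ to the upper corner, by connections that are forced to be disjoint.

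**Lemma 12.** *Let $1\le j<N$, and let $\alpha^\pm$ be the points of Lemma 8 for the wire $\omega=\omega_{j+1}$. Each of the lower pairs*
$$(x_j,y_j),\qquad(x_j,\alpha^-),\qquad(\alpha^-,\bot)$$
*repels each of the upper pairs*
$$(x_{j+1},y_{j+1}),\qquad(x_{j+1},\alpha^+),\qquad(\alpha^+,\top).$$
*All points of the lower pairs lie below $\omega$, and all points of the upper pairs lie above $\omega$.*

*Proof.* The last sentence follows from the definitions.

Let $\mu(pq\,|\,p'q')$ be the total weight of the chords that have $p,q$ on one side and $p',q'$ on the other. For terminals in arms $0$ and $2$, formula (4) gives, chord by chord,
$$D(p,p')+D(q,q')-D(p,q)-D(p',q')=2\mu(pq\,|\,p'q')-2\mu(pp'\,|\,qq').$$
When one of $(p,q),(p',q')$ is a lower pair and the other an upper pair, the wire $\omega$ shows that $\mu(pq\,|\,p'q')>0$. So it suffices to order the points within the pairs so that $\mu(pp'\,|\,qq')=0$. Note that only horizontal wires can separate two points of arm $0$.

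If lane $j$ has level $0$, then $x_j=\alpha^-$. If lane $j+1$ has level $0$, then $x_{j+1}=\alpha^+$.

*Case 1: neither pair is a lane of positive level.* The pairs can then be written as $(\alpha^-,y)$ and $(x,\alpha^+)$, with $y$ below $\omega$ and $x$ above $\omega$. A chord counted by $\mu(\alpha^-x\,|\,y\alpha^+)$ would be a horizontal wire that separates $\alpha^-$ from $\alpha^+$, passes above $x$, and passes below $y$. Lemma 8(a) excludes this.

*Case 2: one pair is a lane $(x_l,y_l)$ of positive level, where $l\in\{j,j+1\}$.* By (2), the other lane has level $0$. So the other pair has the form $(\alpha,y)$ with $\alpha\in\{\alpha^-,\alpha^+\}$. A chord counted by $\mu(\alpha y_l\,|\,y x_l)$ would be a horizontal wire that separates $x_l$ from both $y_l$ and $\alpha$. Lemma 8(b) excludes this. ∎

The same statement holds for the vertical system.

## 5. Every planar realization contains a large grid

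Let $H$ be as in part 2 of Theorem 5, and fix an embedding of $H$ in the sphere. For all terminals $x,y$, fix a shortest path $P(x,y)$ in $H$.

The metric $D$ is integral, and each distance in $H$ differs from it by less than $1/4$. So pairs that repel in $D$ also repel in $\operatorname{dist}_H$, and their paths are vertex-disjoint. Define the following subgraphs of $H$.

- $C_i$ is the union of the paths $P(x,y)$ over all terminals $x,y$ in arm $i$. It is connected.
- $E_i$ is the path $P(u,u')$ for the ring edge $uu'$ between arms $i$ and $i+1$.
- $Z_i=P(z,z_i)\cup P(z_i,u_i)$.
- $Q_j=P(x_j,y_j)$, for $1\le j\le N$, are the *horizontal lane paths*. The *vertical lane paths* $V_1,\dots,V_N$ are defined in the same way from the vertical system.

Lemmas 10 and 11 give two facts.

**(D1)** The $C_i$ are pairwise disjoint, and so are the $E_i$. The path $E_i$ avoids $C_{i+2}$ and $C_{i+3}$.

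**(D2)** Each $Q_j$ avoids $C_1$, $C_3$ and all four $E_i$. Each $V_l$ avoids $C_0$, $C_2$ and all four $E_i$.

To see that $Q_j$ avoids $E_i$, note that each ring edge has an end that is a corner of arm $0$ or arm $2$. One of $\omega_j,\omega_{j+1}$ separates this corner from both $x_j$ and $y_j$, so Lemma 11(a) applies. The argument for $V_l$ is the same.

Let $Q$ be a path from $C_0$ to $C_2$. Stop it at its first vertex in $C_2$. The *core* $Q^\circ$ is the part of the stopped path that starts at its last vertex in $C_0$. The *interior* of the core is obtained by deleting its two end vertices. Define the cores of the $V_l$ in the same way, using $C_1$ and $C_3$.

**Lemma 13.** *For all $j$ and $l$, the interiors of $Q_j^\circ$ and $V_l^\circ$ share a vertex.*

*Proof.* We use the van Kampen–Flores theorem in the plane, which is also a form of the Hanani–Tutte theorem (see [12, Chapter 5]). It states that under any continuous map of $K_5$ into the plane, some two vertex-disjoint edges have intersecting images.

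Map the five vertices of $K_5$ to $z,u_0,u_1,u_2,u_3$. Map its edges to paths in the following connected subgraphs of $H$.

| Edge | Subgraph |
|---|---|
| $zu_i$ | $Z_i$ |
| $u_iu_{i+1}$ | $C_i\cup E_i\cup C_{i+1}$ |
| $u_0u_2$ | $C_0\cup Q_j^\circ\cup C_2$ |
| $u_1u_3$ | $C_1\cup V_l^\circ\cup C_3$ |

For two vertex-disjoint edges of $K_5$, every shortest path used for one has a type disjoint from that of every shortest path used for the other. By Lemma 10, the only possible intersection is between $Q_j^\circ$ and $V_l^\circ$. So these cores share a vertex. By (D2), it is not an end of either core. ∎

**Lemma 14.** *The interiors of $Q_1^\circ,\dots,Q_N^\circ$ are pairwise disjoint. So are the interiors of $V_1^\circ,\dots,V_N^\circ$.*

*Proof.* By symmetry it suffices to treat the horizontal paths.

Choose a path $S_+$ in $E_0\cup C_1\cup E_1$ from $\top$ to $C_2$. Choose a path $S_-$ in $E_3\cup C_3\cup E_2$ from $\bot$ to $C_2$. By (D1) and (D2), these two paths are disjoint from each other and from every $Q_j$.

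Contract $C_2$ to a vertex $\rho$ and delete loops, obtaining an embedded multigraph $H_1$. Then contract $C_0$ to a vertex $\lambda$ and delete loops, obtaining $H_2$. The second contraction does not change the cyclic order of the edges at $\rho$. In $H_2$, the cores $S_\pm^\circ$ and $Q_j^\circ$ are paths from $\lambda$ to $\rho$. Their interiors are unaffected by the contractions.

*Step 1: all the cores $Q_j^\circ$ lie on the same side of the cycle $S_-^\circ\cup S_+^\circ$.*

The interior of $V_1^\circ$ is connected. It avoids all the $C_i$ and all the $E_i$, by (D2) and the definition of a core. So it lies in one open disc $\Omega$ bounded by this cycle. Each $Q_j^\circ$ meets the cycle only in $\lambda$ and $\rho$, and it meets the interior of $V_1^\circ$ by Lemma 13. Thus $Q_j^\circ$ lies in $\Omega$, apart from its ends.

It follows that $Q_j^\circ$ splits $\Omega$ into two open discs. The *upper* disc $\Omega_j$ is bounded by $Q_j^\circ\cup S_+^\circ$. The *lower* disc is bounded by $Q_j^\circ\cup S_-^\circ$.

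*Step 2: for $j<N$, the core $Q_{j+1}^\circ$ lies in $\Omega_j$, apart from its ends.*

With $\alpha^\pm$ as in Lemma 12, consider the following subgraphs of $H$:
$$Y_-=S_-\cup P(\bot,\alpha^-)\cup P(\alpha^-,x_j)\cup Q_j,$$
$$Y_+=S_+\cup P(\top,\alpha^+)\cup P(\alpha^+,x_{j+1})\cup Q_{j+1}.$$
We claim that they are disjoint. We already know that $S_-\cap S_+=\varnothing$. The paths of the lower pairs avoid those of the upper pairs, by Lemma 12. The paths of the upper pairs also avoid $S_-$:

- For $Q_{j+1}$ this follows from (D2).
- The other two paths lie in $C_0$, so they avoid $C_3\cup E_2$ by (D1). They avoid $E_3$ by Lemma 11(a), because $\omega_{j+1}$ separates $\bot$ from their endpoints.

In the same way, the paths of the lower pairs avoid $S_+$. This proves the claim.

Let $e_-,e_j,e_{j+1},e_+$ be the last edges of $S_-^\circ,Q_j^\circ,Q_{j+1}^\circ,S_+^\circ$. Stop $S_-$ and $Q_j$ just before their first vertices in $C_2$. These two initial segments, together with $P(\bot,\alpha^-)\cup P(\alpha^-,x_j)$, form a connected subgraph of $Y_-$ that avoids $C_2$. Hence $H_1$ has a cycle that passes through $\rho$ along $e_-$ and $e_j$, with all its other vertices in $Y_-$. Likewise, $H_1$ has a cycle that passes through $\rho$ along $e_{j+1}$ and $e_+$, with all its other vertices in $Y_+$.

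These two cycles meet only at $\rho$. By the Jordan curve theorem, the pairs $\{e_-,e_j\}$ and $\{e_{j+1},e_+\}$ do not alternate around $\rho$.

Since $Q_j$ and $Q_{j+1}$ are disjoint in $H$, the core $Q_{j+1}^\circ$ lies, apart from its ends, in the upper or the lower disc of $Q_j^\circ$. If it lay in the lower disc, the cyclic order at $\rho$ would be $e_-,e_{j+1},e_j,e_+$, and the pairs would alternate. So it lies in $\Omega_j$.

*Step 3.* By Step 2, $\Omega_1\supset\Omega_2\supset\dots\supset\Omega_N$. For $l>j$, the interior of $Q_l^\circ$ therefore lies in $\Omega_{l-1}\subseteq\Omega_j$, which is disjoint from $Q_j^\circ$. ∎

By Lemmas 13 and 14, the interiors of the horizontal and vertical cores are the two required families. This completes the proof of Theorem 5. ∎

## 6. Proofs of Theorems 1–3

In the situation of Theorem 5, choose a common vertex for each pair of paths, one from each family. These $N^2$ vertices are distinct, so $|V(H)|\ge N^2$.

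The unions of one path from each family are connected and pairwise intersecting, so they form a bramble. A set of fewer than $N$ vertices misses a path of each family, so this bramble has order at least $N$. A graph with a bramble of order $N$ has treewidth at least $N-1$ [14].

In each proof below, we bring the number of terminals up to exactly $k$ by attaching pendant terminals to $z$. An emulator for the enlarged terminal set is also one for the original set.

**Proof of Theorem 1.** We may assume $k\ge304$. Take $m=2$, and let $n$ be the largest power of two with $152n\le k$. Then $N=2n^2-1=\Omega(k^2)$, which gives both lower bounds. Subdividing the edges of $G$ into unit edges gives an unweighted planar graph with $O(W^2)=O(k^4)$ vertices. ∎

**Proof of Theorem 2.** For $f<600$, the claim is the known $\Omega(k^2)$ lower bound for planar emulators of terminals on one face [3]. Otherwise, let $n$ be the largest power of two with $300n\le f$, and put $m=\lfloor k/(4n)\rfloor-36$. Since $k/(4n)\ge75$, we have $m\ge k/(8n)\ge2$. The graph of Theorem 5 has at most $k$ terminals on at most $f$ faces. Moreover,
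$$W=mn^2\ge kn/8\ge kf/4800,$$
so $N^2=\Omega(f^2k^2)$. ∎

**Proof of Theorem 3.** Let $\theta=\min\{k/152,\ \varepsilon^{-1/2}/30\}$. If $\theta<2$, the claimed bound is $O(k)$ and is trivial. Otherwise take $m=2$, and let $n$ be the largest power of two with $n\le\theta$.

Take $\lfloor k/(152n)\rfloor$ disjoint copies of $G$. Join the vertex $z$ of each copy to one new vertex by an edge of length $200W$. The resulting graph is planar, and distances within a copy are unchanged.

Let $H$ be a planar emulator with distortion $1+\varepsilon$. Within one copy, its additive error is at most
$$100W\varepsilon=200n^2\varepsilon\le 2/9<1/4.$$
So Theorem 5 gives $N^2$ vertices of $H$ for each copy. Each of them is within distance $101W$ of a terminal of that copy. Terminals of different copies are at distance at least $400W$ in $H$, so these vertex sets are disjoint. Therefore
$$|V(H)|=\Omega\big((k/n)\,n^4\big)=\Omega(k\theta^3)=\Omega\big(\min\{k^4,k/\varepsilon^{3/2}\}\big).\qquad∎$$

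## 7. Proof of Theorem 4

A *simple arrangement of $x$-monotone pseudolines* is a family of graphs of continuous functions $\mathbb R\to\mathbb R$ in which every two meet exactly once and cross there, and no three are concurrent. A monotone path follows these curves from left to right. A *turn* is a change from one curve to another.

We dualize the drawing of Section 2. The passage from sign patterns to pseudolines is the representation of ABA-free families of Keszegh and Pálvölgyi [8], and a related link between separable sets and monotone paths appears in [13]. See [6] for background on pseudolines. We give the whole argument.

Take $m=2$. The drawing has $W=2n^2$ wires and at most $76n$ marked points. For $1\le j\le W$, define signs as follows:

- for a left marked point $v$, put $\sigma_j(v)=+1$ if $v$ is above $\omega_j$, and $-1$ otherwise;
- for a right marked point $v$, put $\sigma_j(v)=+1$ if $v$ is below $\omega_j$, and $-1$ otherwise.

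**Claim.** *For any marked points $u,v$, one of the sets $\{j:\sigma_j(u)>\sigma_j(v)\}$ and $\{j:\sigma_j(u)<\sigma_j(v)\}$ lies entirely before the other.*

*Proof.* If $u,v$ are in the same column, one of the sets is empty. Otherwise, let $\omega$ be any wire indexed by the first set and $\nu$ any wire indexed by the second.

Suppose both points are on the left, with $u$ further left than $v$. Then $\omega$ passes below $u$ and above $v$, while $\nu$ does the opposite. So the two wires cross between these columns. They do not cross again, so $\omega$ is above $\nu$ at abscissa $0$, and $\nu\prec\omega$. The case of two right points is symmetric.

Suppose $u$ is on the left and $v$ on the right. Then $\omega$ passes below both points and $\nu$ passes above both. The wires cross at most once, so they do not cross between these columns. Hence $\omega\prec\nu$. ∎

For each $j$, order the marked points lexicographically by
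$$(\sigma_j,\sigma_{j-1},\dots,\sigma_1,\sigma_{j+1},\dots,\sigma_W),$$
breaking ties by a fixed order. Two points are thus compared at the last index $\le j$ where their signs differ or, if there is none, at the first index where they differ. By the Claim, their relative order changes at most once as $j$ increases.

For each marked point $v$, let $g_v(j)$ be its rank in the $j$-th order. Let $g_v(W+1)$ be its rank in the reverse of the first order. Interpolate linearly, and extend by constants outside $[1,W+1]$. Every two of these functions cross exactly once. Perturb the values slightly so that all crossings have distinct abscissae. This is a simple arrangement. At abscissa $j\le W$, all curves with $\sigma_j=+1$ lie above all curves with $\sigma_j=-1$.

For lane $j$ we have
$$\sigma_j(x_j)=\sigma_{j+1}(y_j)=+1,\qquad \sigma_{j+1}(x_j)=\sigma_j(y_j)=-1.$$
So $g_{x_j}$ and $g_{y_j}$ cross at a point $w_j$ with abscissa in $(j,j+1)$.

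Let $j<N$. At abscissa $j+1$, the curve $g_{x_{j+1}}$ is above $g_{x_j}$, and $g_{y_{j+1}}$ is below $g_{y_j}$. In particular, these four curves are distinct.

We claim that a curve of lane $j$ crosses a curve of lane $j+1$ at an abscissa between those of $w_j$ and $w_{j+1}$. Suppose not. The curves of lane $j$ meet at $w_j$. So throughout this interval $g_{x_{j+1}}$ is above both of them, and $g_{y_{j+1}}$ is below both. Then $g_{x_{j+1}}$ and $g_{y_{j+1}}$ cannot meet at $w_{j+1}$, a contradiction.

Hence there is a monotone path from $w_j$ to $w_{j+1}$ that turns at such a crossing. Concatenating these paths gives at least $N-1=2n^2-2$ turns on at most $76n$ pseudolines. For a given large $\ell$, take the largest power of two $n$ with $76n\le\ell$, and add steep lines to reach exactly $\ell$ pseudolines. ∎
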